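\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsfonts}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{theorem}[prop]{Theorem}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cZ}{{\cal Z}}
\newcommand{\cD}{{\cal D}}
\newcommand{\cE}{{\cal E}}
\newcommand{\cM}{{\cal M}}
\newcommand{\cS}{{\cal S}}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\Tr}{\mathop{\rm Tr}}
\newcommand{\wick}[1]{\,{:}#1{:}\,}
\newcommand{\prf}{{\noindent\bf Proof\;\;}}
\newcommand{\qed}{{\hfill$\Box$}\medskip}

\begin{document}

\title{Slice Testing and the Mass Gap of the\\
$O(N)$ $\Phi^4_2$ and $\Phi^4_3$ Theories at Large $N$}
\author{Claude}
\date{Autonomous unpublished manuscript}
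\maketitle

\begin{abstract}
We consider the $O(N)$-symmetric $\Phi^4$ theory in two and three dimensions, with both
cutoffs removed and at arbitrary coupling. Whenever the $N=\infty$ gap equation has a positive
solution $m$, we prove that the theory has a mass gap for all large finite $N$. In two dimensions
this covers every temperature. The gap holds in all symmetry sectors, uniformly in $N$, and the
mass of the field tends to $m$. The proof combines the intermediate field representation and
the slice-testing idea of Rivasseau and Wang with a finite volume criterion.
\end{abstract}

\section{Introduction}

Slice testing is a constructive technique introduced by Rivasseau and Wang \cite{RW} in order
to extend the loop vertex expansion \cite{LVE,MLVE} to the $\phi^4_2$ theory. One multiplies
each ultraviolet slice of the propagator by an interpolation parameter and takes a single Taylor
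step in it. This produces a marked propagator, next to which the counterterms can be cancelled
exactly. The gain is a power of the scale. It is large enough to pay for a crude
non-perturbative bound, and for all the logarithmic divergences that were left uncancelled.

We apply this idea to the mass gap problem for the $O(N)$ linear sigma model, that is the
$N$-component $\Phi^4_d$ theory with coupling $\lambda/N$, for $d=2$ and $d=3$. At weak coupling
a gap is classical \cite{GJS,FO,MS}; see \cite{DHYZ} for a recent approach. The $1/N$ expansion
predicts much more. For large $N$ there should be a gap at any coupling, as soon as the gap
equation has a positive solution. For $d=2$ it always has one, however deep the wells of the
classical potential are, so that the mass is generated dynamically.

Let us recall what is known. For $d=2$, Kupiainen proved that the $1/N$ expansion of the pressure
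is asymptotic \cite{Ku2}, and Billionnet and Renouard proved Borel summability in finite volume
\cite{BR}. Convergence to the free field as $N\to\infty$ was obtained on a torus at large mass in
\cite{SSZZ}, then on the plane at every coupling and temperature by Delgadino and Smith \cite{DS}.
The latter authors list two open problems at finite $N$: the uniqueness of the limit of the
periodic measures, and the mass gap. For $d=3$, Shen, Zhu and Zhu proved convergence to the free
field on a fixed torus, at large mass or small coupling \cite{SZZ}. They ask whether this
restriction can be lifted and whether infinite volume can be reached.

More is known when the ultraviolet cutoff is kept. The large $N$ gap of the nonlinear sigma
model was proved in \cite{Ku1,Ko,IT}. Very recently exponential decay was established for the
planar lattice spin model at all temperatures and all $N\ge3$ \cite{OA1,DHY}, and a gap in all
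sectors for $N=4$ \cite{OA2}. These results concern spins of fixed length, and do not apply to
the ultraviolet limit of the $\Phi^4$ theories.

In this paper we prove, for $d=2,3$, for any coupling, any solution $m>0$ of the gap equation
and all $N\ge N_0$, that the periodic measures converge when both cutoffs are removed. The limit
has a unique vacuum and a gap of at least $m/30$. As $N\to\infty$ each component tends to the
free field, and its mass tends to $m$ (Theorem \ref{main}). This solves both problems of
\cite{DS} at large $N$, and gives the infinite volume, arbitrary coupling convergence asked for
in \cite{SZZ}. Our $N_0$ depends on the parameters, so we do not prove the stronger conjecture
that every $N\ge3$ is massive in $d=2$. The constant $1/30$ is not optimal, and we do not study
invariance under rotations of space.

The proof takes place on tori of side of order $\log N$. There the momenta below $N^{1/12}$ are
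treated with loop vertices and the norm bound on their resolvents, and every higher slice is
tested. Nelson's bound, which is the non-perturbative input of \cite{RW}, is too weak for $d=3$.
We replace it by an estimate uniform in $N$, based on the stochastic control method of Barashkov
and Gubinelli \cite{BG}. Since the marked propagator pays for all logarithms, we need only the
first of their changes of variables, and no paracontrolled calculus. To pass from these tori to
infinite volume we use the box-doubling criterion of \cite{OA2}, extended to higher dimensions in
\cite{Gr}. We reprove the form we need, and add a twisted version which identifies the mass.

\section{The Model and its Slice-Testing Formula}

Fix $d\in\{2,3\}$, $\lambda>0$, $m>0$ and $a\in\R$, and put $g=\lambda/N$. Let $\T$ be a periodic
lattice of spacing $\eps=2^{-J}$, with sides $\ell=(\ell_1,\dots,\ell_d)$ and volume $|\T|$. We
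write $\int$ for $\eps^d\sum_x$, and $\la\cdot,\cdot\ra$, $\|\cdot\|_p$ for the associated scalar
product and norms. Vectors and matrices carry the Euclidean norm. Translation invariant operators
are identified with their kernels, and under an integral sign products of kernels are pointwise.

Let $A=-\Delta+m^2$ and $\|f\|_{H^1}=\|A^{1/2}f\|_2$, and let $G$ be the kernel of $A^{-1}$ on the
infinite lattice. The partition function of the field $\Phi:\T\to\R^N$ is
\begin{align}
\cZ(\ell)&=\int d\Phi\;\exp\Bigl(-\frac12\la\Phi,A\Phi\ra
-\int\Bigl[\frac g4|\Phi|^4+\frac{r_\eps}2|\Phi|^2\Bigr]\Bigr),\label{model}\\
r_\eps&=\frac aN-(N+2)g\,G(0)+{\bf 1}_{d=3}\;2(N+2)g^2\int G^3 .\nonumber
\end{align}
These are the usual tadpole and sunset counterterms. They do not depend on $\ell$. Expectations
in the normalized measure are denoted $\la\cdot\ra_\ell$.

We have parametrized the theory by the solution $m$ of its gap equation. For $d=2$, consider the
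potential $\frac{\lambda}{4N}\wick{(|\Phi|^2-N\beta)^2}$ of \cite{DS}, Wick ordered with the unit
mass covariance of the plane. By Wick reordering it corresponds to
\begin{equation}
\frac{m^2}{\lambda}+\frac{\log m}{2\pi}=-\beta,\qquad a=-\frac\lambda\pi\log m,
\end{equation}
and this has a solution for every real $\beta$. For $d=3$ the renormalized squared mass, defined
with the massless tadpole, is $m^2+\lambda m/4\pi+O(1/N)$. Hence $m>0$ covers the whole massive
phase of the $N=\infty$ theory.

From now on we fix $0<\eta\le1/25$, take $N$ large, and assume
\begin{equation}\label{standing}
\eps\le 1/N,\qquad \ell_i\ge L\equiv\bigl\lceil(1+\eta)m^{-1}\log N\bigr\rceil .
\end{equation}
Constants in $\lesssim$ and $O(\cdot)$ may depend on $d,\lambda,m,a,\eta$, but not on $N$, $\eps$,
$\T$ or the scales. We use the standard fact that for any $m'<m$ the infinite lattice kernels of
$A^{-1}$ and $\log A$ are $O(e^{-m'|x|_\infty})$ for $|x|\ge1$, uniformly in small $\eps$. By
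periodization,
\begin{equation}\label{free}
\delta\equiv A^{-1}(0)-G(0)=O(N^{-1-0.95\eta}),\qquad
\Tr\log A=|\T|\bigl({\rm const}+O(N^{-1-0.95\eta})\bigr).
\end{equation}
Here and below ``const'' means a number which does not depend on the torus, nor on the source
introduced below. It may depend on $N$, $\eps$ and the scale. Traces of scalar operators do not
include a sum over the $N$ colors.

\subsection{Slices}

We use slices which are polynomials in $A$, in the spirit of \cite{Ba}. Define the operator
$\theta$, with spectrum in $(0,\pi/2]$, by $\sin\theta=\eps A^{1/2}/4$. For $0\le j\le J$ put
\[
\chi_j=\Bigl(\frac{\sin n\theta}{n\sin\theta}\Bigr)^{20},\quad n=2^{J-j};\qquad
C_0=\frac{\chi_0}{A},\qquad C_j=\frac{\chi_j-\chi_{j-1}}{A}\quad(j\ge1).
\]
Since $\chi_J=1$, the $C_j$ add up to $A^{-1}$. Each $\chi_j$ is a polynomial in $A$ of degree
$10(n-1)$ with constant term $1$. So for $j\ge1$ the kernel $C_j$ has range at most
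$20\cdot2^{-j}$, and does not depend on the torus. We have
$\chi_{j-1}=\chi_j\cos^{20}n\theta$, $n\sin\theta=2^{-j}A^{1/2}/4$ and
$1-\cos^{20}n\theta\le10n^2\sin^2\theta$. Therefore
\begin{equation}\label{symbol}
0\le\hat C_j(p)\lesssim4^{-j}(1+2^{-j}|p|)^{-20}.
\end{equation}
It follows that $\|C_j\|_\infty\lesssim2^{(d-2)j}$ and $\|\nabla C_0\|_\infty\lesssim1$. In both
dimensions
\begin{equation}\label{slice}
\|C_j\|_\infty\lesssim2^j,\qquad\|C_j\|_1\lesssim4^{-j},
\end{equation}
where for $j=0$ the last bound comes from $\|A^{-1}\|_1=m^{-2}$.

We switch the slices on one after the other, with a single parameter $0\le t\le J+1$. Writing
$C_s$ for $C_{\lfloor s\rfloor}$, we put
\[
\Lambda=2^t,\qquad\Gamma_t=\int_0^tC_s\,ds,
\]
and, for $t\ge1$,
\[
\Gamma'_t=\Gamma_t-C_0,\qquad b_t=2(N+2)g^2\int(\Gamma'_t)^3=O(t/N).
\]
Define $a'$ by $r_\eps=a'/N-(N+2)gG(0)+b_{J+1}$. The difference $a'-a$ is a bounded multiple of
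$\int[G^3-(\Gamma'_{J+1})^3]$ if $d=3$, and of $\int(\Gamma'_{J+1})^3$ if $d=2$. In both cases
the sum over slices converges uniformly in $\eps$. Hence $a'=O(1)$, and $a'$ has a limit as
$\eps\to0$. The interaction with cutoff $t$ is
\begin{equation}
V_t(\phi)=\int\Bigl[\frac g4\wick{|\phi|^4}+\frac{\mu_t}2\wick{|\phi|^2}\Bigr],\qquad
\mu_t=\frac{a'}N+(N+2)g\delta+b_t=O(t/N),
\end{equation}
with Wick ordering relative to $\Gamma_t$.

To include a source $h$, with $\|h\|_2\le1$, we shift the field by $k=A^{-1}h$. Let $W_t$ have
$N$ independent Gaussian components of covariance $\Gamma_t$, and put
\[
Z_t(k)=\E\,e^{-V_t(W_t+k)} .
\]
We call $\nu_{t,k}$ the law of $W_t+k$ weighted by $e^{-V_t}/Z_t(k)$. Undoing the Wick ordering at
$t=J+1$ gives
\begin{align}
\log\cZ&=-\frac N2\Tr\log A+\log Z_{J+1}(0)
-|\T|\Bigl({\rm const}+\frac{a'+Nb_{J+1}}2\,\delta+\frac{N(N+2)g}4\,\delta^2\Bigr),\label{link}\\
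\la e^{\la h,\Phi\ra}\ra_\ell&=e^{\frac12\la h,A^{-1}h\ra}\,Z_{J+1}(k)/Z_{J+1}(0).\label{source}
\end{align}
We drop the index $t$ when it is fixed.

\subsection{Intermediate Field Representation}

Put $\tau=\Gamma(0)$, $z=\mu/g-2\tau$ and $\alpha=\sqrt{2g}$. Completing the square,
\[
V(\phi)=\frac g4\int\bigl(|\phi|^2-N\tau+z\bigr)^2-|\T|\Bigl(\frac{\lambda\tau^2}2+\frac{gz^2}4\Bigr).
\]
Introducing a scalar white noise $\sigma$, we get
\begin{equation}\label{IF}
Z_t(k)=e^{|\T|(\lambda\tau^2/2+gz^2/4)}\;\E_\sigma I(\sigma),\qquad
I(\sigma)=\E_W\,e^{-\frac{i\alpha}2\la\sigma,|W+k|^2-N\tau+z\ra}.
\end{equation}
Clearly $|I|\le1$. With $\log_2(1+x)=\log(1+x)-x$, $\tilde\sigma=\Gamma^{1/2}\sigma\Gamma^{1/2}$ and
$f=\Gamma^{1/2}\sigma k$, the Gaussian integral over $W$ gives a loop vertex and a resolvent:
\begin{equation}\label{loop}
I(\sigma)=\exp\Bigl(-\frac N2\Tr\log_2(1+i\alpha\tilde\sigma)-\frac{i\alpha}2\la\sigma,z+|k|^2\ra
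-\frac{\alpha^2}2\la f,(1+i\alpha\tilde\sigma)^{-1}f\ra\Bigr).
\end{equation}
We shall use this formula at the scale $t_0$, defined as the first integer with
$2^{t_0}\ge N^{1/12}$.

\subsection{Testing a Slice}

The slices above $t_0$ are tested by differentiating in $t$. The derivative creates a
\emph{marked propagator} $C=C_t$. We cancel the counterterm against the sunset which contains this
propagator, and make no other cancellation. Let $\xi(\phi)=g\wick{|\phi|^2\phi}$.

\begin{lemma}\label{test}
For non-integer $t>1$ we have $\frac d{dt}\log Z_t(k)=\int(R_0+R_2+R_*)\,d\nu_{t,k}$, where
\begin{itemize}
\item $R_0=|\T|\bigl({\rm const}+\frac N2\dot b_t\,\delta+O(\Lambda^{-1})\bigr)$ is a number;
\item $R_2=\frac12\wick{\la\phi,\Sigma\phi\ra}$, with
$|\hat\Sigma(p)|\lesssim N^{-1}\Lambda^{-1}(1+|p|)$;
\item $R_*=R_4+R_6+\mu\la\phi,C\xi(\phi)\ra+\frac12\mu^2\la\phi,C\phi\ra$, where $R_4$ and $R_6$ are
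the terms of degree $4$ and $6$ in the expansion of $\frac12\la\xi(\phi),C\xi(\phi)\ra$ into Wick
monomials.
\end{itemize}
\end{lemma}

\prf We use Gaussian integration by parts, as in \cite{Pol}. The term in which $C$ contracts twice
to the same vertex cancels the derivative of the Wick ordering. What is left is the expectation of
\[
\frac12\la V',CV'\ra-\frac{\dot b}2\int\wick{|\phi|^2},\qquad V'=\xi(\phi)+\mu\phi,\qquad
\dot b=6(N+2)g^2\int C\Gamma'^2 .
\]
In $\xi(x)\cdot\xi(y)$ the terms with three and with two contractions are
\[
2N(N+2)g^2\,\Gamma(x-y)^3\qquad{\rm and}\qquad6(N+2)g^2\,\Gamma(x-y)^2\wick{\phi(x)\cdot\phi(y)} .
\]
This gives the decomposition, with
\[
R_0=N(N+2)g^2|\T|\int C\Gamma^3,\qquad
\hat\Sigma(p)=6(N+2)g^2\int C\,\bigl[\Gamma^2\cos(p\cdot x)-\Gamma'^2\bigr].
\]
Now $\Gamma=\Gamma'+C_0$, $\|\Gamma'\|_\infty\lesssim\Lambda$, $\|C\|_1\lesssim\Lambda^{-2}$, and
$|x|\lesssim\Lambda^{-1}$ on the support of $C$. The bound on $\hat\Sigma$ follows. Since $C_0$ is
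Lipschitz, we also have
\[
\int C\Gamma^3=\int C\Gamma'^3+3C_0(0)\int C\Gamma'^2+O(\Lambda^{-1}).
\]
We conclude with $C_0(0)={\rm const}+\delta$. \qed

\section{The Thermodynamic Limit}

For each direction $i$ we can write $\cZ(\ell)=\Tr e^{-\ell_iH_i}$, where the transfer operator
$e^{-\eps H_i}$ depends only on the other sides. It is a Gaussian convolution multiplied on both
sides by a rapidly decaying positive function. It is therefore a positive trace class operator
with a positive kernel. Let $E_0<E_1\le\cdots$ be the eigenvalues of $H_i$. Then
\begin{equation}\label{psi}
\log\cZ=-\ell_iE_0+\psi_i,\qquad\psi_i=\log(1+x_i),\qquad x_i=\sum_{n\ge1}e^{-\ell_i(E_n-E_0)}.
\end{equation}
The quantity $x_i$ decreases with $\ell_i$. If $\ell_i$ is multiplied by $r\ge1$, then $x_i$ is
replaced by at most $x_i^r$. The next lemma is the criterion of \cite{OA2,Gr}, in a form which
allows arbitrary sides.

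\begin{lemma}\label{double}
There is a numerical constant $c_0$ with the following property. Suppose that for some $e$
\begin{equation}\label{hyp}
\bigl|\log\cZ(\ell)-e|\T|\bigr|\le\vartheta\qquad\mbox{for all }\ell\in\{L,2L\}^d,
\end{equation}
with $c_0\vartheta\le1/2$. Define $\gamma$ by $e^{-\gamma L}=c_0\vartheta$, and put $L_n=2^nL$. Then,
whenever all sides are at least $L_n$,
\begin{equation}\label{pure}
\psi_i(\ell)\le e^{-\gamma L_n}\prod_{j\ne i}(\ell_j/L_n).
\end{equation}
\end{lemma}

\prf Consider $u=\log\cZ-e|\T|$ as a function of one side $s$. It is the sum of $\psi(s)$ and a
multiple of $s$. If $|u(L)|$ and $|u(2L)|$ are at most $\vartheta'$, then
\[
\psi(L)\le2\psi(L)-\psi(2L)=2u(L)-u(2L)\le3\vartheta' .
\]
Since $u(s)-(s/L)u(L)=\psi(s)-(s/L)\psi(L)$, we also get $|u(s)|\le4\vartheta's/L$ for $s\ge L$.
Apply the second bound successively in the directions $j\ne i$, and then the first in direction
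$i$. For all sides at least $L$ this gives
\begin{equation}\label{pure0}
\psi_i(\ell)\le48\,\vartheta\prod_{j\ne i}(\ell_j/L).
\end{equation}
Using this at $\ell_i=L$ and squaring, we find $\psi_i=O(\vartheta^2)$ on $[2L,4L]^d$. By
\eqref{psi}, $|\T|^{-1}\log\cZ$ then varies by $O(\vartheta^2L^{-d})$ on this set. So \eqref{hyp}
holds at length $2L$ with a new $e$ and with defect $c_0\vartheta^2$, if $c_0$ is large enough. By
induction it holds at length $L_n$ with defect $c_0^{-1}(c_0\vartheta)^{2^n}=c_0^{-1}e^{-\gamma L_n}$.
Then \eqref{pure0} at that length gives \eqref{pure}. \qed

Hypothesis \eqref{hyp} is demanding. It asks for an error which tends to zero, whereas $\log\cZ$ is
of order $N$ and diverges as $\eps\to0$. Most of the next section is devoted to checking it.

\begin{prop}\label{finite}
For $N$ large, $\eps\le1/N$, all sides in $[L,2L]$ and $\|h\|_2\le1$,
\[
\bigl|\log\cZ(\ell)-{\rm const}\,|\T|\bigr|\le N^{-0.9\eta},\qquad
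\bigl|\log Z_{J+1}(k)-\log Z_{J+1}(0)\bigr|\le N^{-0.9\eta}.
\]
\end{prop}

We regard lattice fields as periodic distributions on $\R^d$. An \emph{observable} is a bounded
continuous function of finitely many $\la h,\Phi\ra$, with $h$ smooth and compactly supported. Its
support is the union of the supports of these $h$. Our main result is the following.

\begin{theorem}\label{main}
Let $d\in\{2,3\}$, $\lambda>0$, $m>0$ and $a\in\R$. There is $N_0$ such that the following holds
for $N\ge N_0$.
\begin{itemize}
\item[(i)] As $\eps\to0$ and the side tends to infinity, in any manner, the measures \eqref{model}
on cubic tori converge weakly to a measure $\nu^N$. It is translation invariant, $O(N)$ invariant
and reflection positive, and all its moments are finite.
\item[(ii)] If the supports of two observables are separated by a slab of width $r$ orthogonal to
a coordinate axis, then
\[
|\nu^N(FF')-\nu^N(F)\nu^N(F')|\le\|F\|_\infty\|F'\|_\infty\,e^{-mr/30}.
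\]
Hence the Osterwalder--Schrader Hamiltonian $H$ has a unique vacuum and no spectrum in $(0,m/30)$.
\item[(iii)] Let $m_N$ be the mass of the field, that is the bottom of the spectrum of $H$ on the
closed span of the vectors $\la f,\Phi_1\ra$, with $f$ supported at positive times. As $N\to\infty$,
$m_N\to m$ and $\Phi_1$ converges in law to the free field of mass $m$.
\end{itemize}
\end{theorem}

\section{The Bounds}

In the first three subsections we fix $t$ with $|\T|\le t^4$. For a random variable $F$ and a number
$c$ we write $F\preceq c$ if
\[
(\E|F|^p)^{1/p}\le O_{p,\kappa}(1)\,\Lambda^\kappa c\qquad\mbox{for all }p<\infty,\ \kappa>0 .
\]
Thus powers of $t$ and of $|\T|$ are $\preceq1$. We use freely that all the moments of a Hilbert
space valued Gaussian polynomial of bounded degree are equivalent, with constants independent of
the dimension \cite{Ja}.

\subsection{Perturbative Bounds}

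Call a kernel \emph{admissible} if it is a sum over scales $0\le j\le t$ of kernels obeying
\eqref{slice}. Examples are $C_s$ and $\Gamma_s$ for $s\le t$, and
\[
S=\Gamma_t+A^{-2},
\]
in which $A^{-2}$ has scale $0$. The \emph{melon} is the graph with two vertices joined by four
lines. The \emph{triangle} has three vertices, each pair being joined by two lines. We need only
the simplest form of multiscale power counting \cite{Riv}.

\begin{lemma}\label{power}
Fix a connected graph without tadpoles, with all degrees at most $4$, which is not the melon. Put
admissible kernels on its lines, except that one line may carry $A^{-1}$. Then the integral over the
vertex positions is $\preceq1$.

Suppose moreover that some line, which is not part of a triple line, carries only scales $\ge s$.
Then the integral is $\preceq2^{-s}$, unless the graph is the triangle. For the triangle this bound
holds for the terms in which some line has scale $0$.
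\end{lemma}

\prf Fix the scale $j$ of each line and choose a spanning tree greedily, starting from the highest
scales. Use $L^1$ norms on the tree and $L^\infty$ norms elsewhere. Up to a constant we get
\[
|\T|\prod_{\rm lines}2^{j}\prod_{\rm tree\ lines}2^{-3j}=|\T|\prod_{i\ge1}\prod_{\cal G}2^{\omega({\cal G})},
\qquad\omega=l-3(n-1).
\]
Here $\cal G$ runs over the connected components formed by the lines of scale $\ge i$, and has $l$
lines and $n\ge2$ vertices. Since $l\le2n$ and the melon is excluded, $\omega\le-1$ except for the
triple line and the triangle, where $\omega=0$. The triangle can occur as a component only if it is
the whole graph and no line has scale $0$.

So each factor is at most $1$. Under the second hypothesis each level $1\le i\le s$ gives a factor
$1/2$. There are $\preceq1$ attributions of scales $\le t$. Higher scales occur only on the line
$A^{-1}$, where each level gives a summable factor $1/4$. \qed

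By a \emph{Feynman graph} we mean a connected vacuum graph without tadpoles, made of $n_4$ quartic
vertices of weight $g$ and $n_2$ quadratic vertices of weight $\mu$. It has $2n_4+n_2$ lines, and each
color loop uses at least two of them. The color sums therefore give at most $O(N^{n_4+n_2/2})$,
which is compensated by the weights. Hence \emph{the bounds of Lemma \ref{power} hold for Feynman
graphs uniformly in $N$.}

Let $B$ be a standard Brownian motion in $L^2(\T;\R^N)$. Following \cite{BG} we put
\[
W_s=\int_0^sC_r^{1/2}dB_r,\qquad\xi_s=g\wick{|W_s|^2W_s},\qquad
Y=-\int_0^tC_s\xi_s\,ds,\qquad X=W+Y,
\]
where $W=W_t$, and polynomials in $W_s$ are Wick ordered relative to $\Gamma_s$. By It\^o's formula
\begin{equation}\label{ito}
\frac g4\int\wick{|W|^4}=\int_0^t\la\xi_s,dW_s\ra,\qquad d\xi_s=M_s\,dW_s,\qquad
M_s=g\wick{|W_s|^2{\bf 1}+2W_s\otimes W_s}.
\end{equation}
Let $\cS=\{0,1,\dots,\lfloor t\rfloor\}\cup\{t\}$. For $s\in\cS$ define
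\begin{align*}
\cD_s&=g\bigl(\wick{W\otimes W}-\wick{W_s\otimes W_s}\bigr),\\
P&=\frac\mu2\int\wick{|W|^2}+V(X)-V(W)+\frac12\int_0^t\la\xi_r,C_r\xi_r\ra\,dr .
\end{align*}
Finally put $\|F\|_{(p)}=\|A^{-1}F\|_p+\|\nabla A^{-1}F\|_p$.

\begin{lemma}\label{gauss}
Uniformly in $s\in\cS$ and $r\le t$:
\begin{itemize}
\item[(a)] $\|Y\|_8\preceq1$, $\|Y\|_{H^1}\preceq\Lambda^{1/2}$ and $\|M_r\|_4\preceq2^r$;
\item[(b)] $\|\sqrt g\,(W-W_s)\|_{(\infty)}\preceq2^{-s/2}$ and $\|\sqrt g\,W_s\|_{(\infty)}\preceq1$;
\item[(c)] $\|\cD_s\|_{(4)}\preceq1$, and $\|F\|_{(4)}\preceq N^{-1/2}$ for
$F=g\wick{|W|^2}$, $gW\cdot Y$ and $gW\otimes Y$;
\item[(d)] $\|S^{1/2}(V'(X)-\xi_t)\|_2\preceq1$ and $P-\E P\preceq1$;
\item[(e)] the operator $S^{1/2}\cD_sS^{1/2}$ on $L^2(\T;\R^N)$ has norm $\preceq N^{-1/4}+2^{-s/4}$.
\end{itemize}
\end{lemma}

\prf In a Wick expansion, each $Y$ is a quartic vertex attached by a line $C_r$, and contractions
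are lines $\Gamma_{r\wedge r'}$. The time integrals cost powers of $t$. Wick ordering excludes
tadpoles.

(a) $\E\|Y\|_2^2$ is given by a graph with three vertices and prefactor $2N(N+2)g^2$, so it is
$\preceq1$. Translation invariance and equivalence of moments give the $L^8$ bound. Since
$\Gamma_t\le A^{-1}$, we have $\|Y\|_{H^1}^2\le\int\la\xi_r,C_r\xi_r\ra dr$, whose mean is
$\lesssim|\T|\int4^{-r}8^rdr$. Also $\E|M_r(x)|^2\lesssim g^2N^2\Gamma_r(0)^2$.

(b) Let $w$ be the part of $W$ in slice $j$, and let $F$ be $\sqrt gA^{-1}w$ or
$\sqrt g\,\nabla A^{-1}w$. By \eqref{symbol}, $\E|F(x)|^2\lesssim2^{-j}$ and
$\E|\nabla F(x)|^2\lesssim2^j$. Use the Sobolev inequality
$\|F\|_\infty\le O_p(1)\,2^{jd/p}(\|F\|_p+2^{-j}\|\nabla F\|_p)$ with $p$ large, and sum over $j$.

(c) By translation invariance and equivalence of moments it is enough to bound $\E\la F,A^{-1}F\ra$.
For an entry of $\wick{W_s\otimes W_s}$ this is a triple line, hence $\preceq1$. There are $N^2$ entries,
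and $\wick{|W|^2}$ is a sum of $N$ independent centered ones. This settles $\cD_s$ and $g\wick{|W|^2}$.

For the product of component $i$ of $W$ and component $i'$ of $Y$ we get graphs with four vertices, a
factor $g^2$, and a sum over the inner colors $c,c'$ of the two $\xi$'s. If $c\notin\{i,i'\}$, the term
vanishes unless $c'=c$. So there are $O(N)$ terms, and the result is $\preceq1/N$. Summing over
components, both $W\cdot Y$ and $W\otimes Y$ have norm $\preceq\sqrt N$.

(d) Each term of $V'(X)-\xi_t$ and of $P$ is connected, and contains either a vertex $\mu$ or at least
two vertices. The second moment in the first case, and the variance in the second, are therefore sums
of Feynman graphs other than the melon.

(e) The fourth power of the norm is at most the non-negative polynomial $\Tr(S\cD_s)^4$, where the
trace includes colors. Its mean is a sum of graphs with four vertices on a cycle of four lines $S$.
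The color loops alternate between lines $S$ and contractions. Graphs with at most three loops are
$\preceq g^4N^3\lesssim1/N$.

If there are four loops, each $S$ is doubled by exactly one contraction, so there is no triple line.
Write $W=W_s+(W-W_s)$. Every term of $\cD_s$ contains the second field, so some line carries only scales
$\ge s$. These graphs are $\preceq2^{-s}$. \qed

\subsection{Non-Perturbative Bound I: The Interacting Field}

We now prove the estimate which replaces Nelson's bound. It says that the interacting field is $X$
plus a regular remainder. The norm of the remainder, \emph{summed over all $N$ components}, is
$\preceq1$.

The difficulty is that the quartic term has the small coefficient $g$. Using it to absorb quadratic
terms of order one would cost a factor $N$. Instead we keep the low slices inside a positive square.
For any field $K$ and $s\in\cS$ put
\begin{gather*}
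\rho(K)=V(X+K)-V(X)-\la V'(X),K\ra,\\
q=\sqrt g\,\bigl(2W_s\cdot K+|K|^2\bigr),\qquad\cE=1+\|S^{-1/2}K\|_2+\|q\|_2 .
\end{gather*}
Since $S\lesssim A^{-1}$, we have $\|K\|_4\lesssim\|K\|_{H^1}\lesssim\|S^{-1/2}K\|_2$. Below $Q$ denotes a
random variable with $1\le Q\preceq1$, which may change from line to line. It does not depend on $K$. As
$\cS$ has at most $t+2$ elements, it can also be taken independent of $s$.

\begin{lemma}\label{square}
Almost surely, for all $K$ and all $s\in\cS$,
\[
\Bigl|\rho(K)-\frac14\|q\|_2^2\Bigr|\le Q\bigl(2^s\cE^{3/2}+{\bf 1}_{s<t}\,2^{-s/4}\cE^2\bigr).
\]
\end{lemma}

\prf Expanding the polynomial $V$ gives the identity
\begin{equation}\label{rho}
\rho-\frac14\|q\|_2^2=\frac12\la K,FK\ra+g\int(Y\cdot K)|K|^2
+g\int\bigl((W-W_s)\cdot K\bigr)|K|^2+\la K,\cD_sK\ra,
\end{equation}
where
\[
F=\bigl(g\wick{|W|^2}+2gW\cdot Y+g|Y|^2+\mu-2g\Gamma_s(0)\bigr){\bf 1}
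+2g\,(W\otimes Y+Y\otimes W+Y\otimes Y).
\]
For any field $f$, summation by parts and H\"older's inequality give
\begin{equation}\label{dual}
|\la f,K\otimes K\ra|\lesssim\|f\|_{(4)}\|K\|_4\|K\|_{H^1},\qquad
|\la f,|K|^2K\ra|\lesssim\|f\|_{(\infty)}\|K\|_4^2\|K\|_{H^1}.
\end{equation}
The first bound also holds for $\la f,|K|^2\ra$ with $f$ scalar, and with $\|f\|_4$ in place of
$\|f\|_{(4)}$.

Put $y=\sqrt g\,\|K\|_4^2$. By the definition of $q$, \eqref{dual} and Lemma \ref{gauss}(b),
\[
y^2=\sqrt g\int q|K|^2-2g\int(W_s\cdot K)|K|^2\le\|q\|_2\,y+Qy\|K\|_{H^1}.
\]
Hence $y\le Q\cE$ and $\|K\|_4\le QN^{1/4}\cE^{1/2}$. We now bound the four terms of \eqref{rho} with
Lemma \ref{gauss}.
\begin{itemize}
\item By (a) and (c), the first is at most $Q2^sN^{-1/2}\|K\|_4\cE\le Q2^s\cE^{3/2}$.
\item By (a), the second is at most $g\|Y\|_4\|K\|_4^3\le Q\cE^{3/2}$.
\item By (b), the third is at most $Q2^{-s/2}y\cE\le Q2^{-s/2}\cE^2$.
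\item If $N\ge2^s$, the fourth is at most $Q2^{-s/4}\cE^2$ by (e). If $N<2^s$, it is at most
$Q\|K\|_4\cE\le Q2^s\cE^{3/2}$ by (c).
\end{itemize}
The last two terms vanish when $s=t$. \qed

\begin{prop}\label{coupling}
On a suitable probability space there are a Brownian motion $B$ and a random field $K$ such that
$X+K$ has law $\nu_{t,k}$ and $\|S^{-1/2}K\|_2\preceq1$.
\end{prop}

\prf We use F\"ollmer's drift \cite{Fo}. Write the bounded positive density $e^{-V}/Z$, with $Z=Z_t(k)$,
as the final value of an exponential martingale, and apply Girsanov's theorem. Under the weighted
measure we obtain a Brownian motion $B$ and an adapted process $u$ such that
$\phi=W+k+\int_0^tC_r^{1/2}u_r\,dr$ has law $\nu_{t,k}$, and almost surely
\begin{equation}\label{follmer}
V(\phi)+\int_0^t\la u,dB\ra+\frac12\int_0^t\|u\|_2^2=-\log Z .
\end{equation}
The process $\int_0^r\la u,dB\ra+\frac12\int_0^r\|u\|_2^2$ is the logarithm of the martingale, so it is
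bounded above. By stopping and the Burkholder--Davis--Gundy inequality, all the moments of
$\int\|u\|_2^2$ are finite.

Put
\[
v_r=u_r+C_r^{1/2}\xi_r,\qquad U^2=\int_0^t\|v\|_2^2,\qquad K_r=k+\int_0^rC_{r'}^{1/2}v_{r'}\,dr',\qquad K=K_t .
\]
Then $\phi=X+K$. By the Cauchy--Schwarz inequality $\|S^{-1/2}K_r\|_2^2\le1+U^2$, so we must show that
$U\preceq1$. By \eqref{ito},
\[
\int_0^t\la\xi_r,\dot K_r\ra dr=\la\xi_t,K\ra-\int_0^t\la M_rK_r,dW_r\ra .
\]
With this identity and the first one in \eqref{ito}, equation \eqref{follmer} becomes
\begin{equation}\label{balance}
\rho(K)+\frac12U^2=-\log Z-P-\la V'(X)-\xi_t,K\ra-\cM,\qquad
\cM=\int_0^t\la v_r+C_r^{1/2}M_rK_r,dB_r\ra .
\end{equation}

For any adapted drift of finite mean energy, the mean of the left hand side of \eqref{follmer} is at
least $-\log Z$. This is the easy half of the Bou\'e--Dupuis formula \cite{BD}. We apply it to the drift
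with $v=0$, and use Lemma \ref{square} with $K=k$ and $s=0$, for which $\cE\lesssim1$. We get
\[
-\log Z\le\E P+\E\bigl[\la V'(X)-\xi_t,k\ra+\rho(k)\bigr]\le\E P+\E Q .
\]
By Lemma \ref{gauss}(d), the right hand side of \eqref{balance} is thus at most $Q(1+U)+|\cM|$.
Lemma \ref{square} now gives, simultaneously for all $s\in\cS$,
\begin{equation}\label{closing}
\cE^2\le Q\bigl(2^s\cE^{3/2}+{\bf 1}_{s<t}\,2^{-s/4}\cE^2\bigr)+O(1)|\cM| .
\end{equation}

We fix this last $Q$. Since \eqref{closing} holds pathwise, $s$ may depend on it. Take the first integer
$s$ with $2^{s/4}\ge2Q$ if this integer is less than $t$, and $s=t$ otherwise. In both cases
$2^s\lesssim Q^4$, and the term in $\cE^2$ can be absorbed. Hence
\[
U^2\lesssim Q^{20}+|\cM| ,
\]
provided $\cE$ controls $U$. To ensure this we replace $\cE$ from \eqref{closing} on by
$2+U+\|q\|_2$. This is legitimate: the new quantity is larger, so Lemma \ref{square} still applies, and its
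square is $\lesssim1+\frac12U^2+\frac14\|q\|_2^2$, which is what \eqref{balance} bounds.

The quadratic variation of $\cM$ is $\lesssim(1+U)^2\bigl(1+\int_0^t4^{-r}\|M_r\|_4^2\,dr\bigr)$. By
Lemma \ref{gauss}(a) and the Burkholder--Davis--Gundy inequality, the number $w=(\E U^{2p})^{1/2p}$ therefore
satisfies $w^2\le O_{p,\kappa}(1)\Lambda^\kappa(1+w)$. As $w$ is finite, $U\preceq1$. \qed

\subsection{Non-Perturbative Bound II: The Marked Propagator}

The marked propagator now provides a power of $\Lambda$, which beats all the losses hidden in $\preceq$.

\begin{prop}\label{flow}
For non-integer $t$ with $|\T|\le t^4$, and any $\kappa>0$,
\[
\frac d{dt}\log Z_t(k)=|\T|\Bigl({\rm const}+\frac N2\dot b_t\,\delta\Bigr)+O_\kappa(\Lambda^{-1/2+\kappa}).
\]
\end{prop}

\prf We evaluate $R_2$ and $R_*$ of Lemma \ref{test} on the field $W+Y+K$ of Proposition \ref{coupling}.
First,
\[
R_2(W+Y+K)=R_2(W)+\la W,\Sigma Y\ra+\la W,\Sigma K\ra+\frac12\la Y+K,\Sigma(Y+K)\ra .
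\]
The first term has mean zero. So has the second, because $W$ and $Y$ lie in different Wiener chaoses. The
other two are bounded by constants times
\[
N^{-1}\Lambda^{-1}\|W\|_2\|K\|_{H^1}\qquad{\rm and}\qquad\Lambda^{-1}\|Y+K\|_2\|Y+K\|_{H^1}.
\]
Both are $\preceq\Lambda^{-1/2}$, since $\|W\|_2\preceq(N\Lambda)^{1/2}$.

For $R_*$, observe that \emph{the marked propagator never belongs to a triple line}. Indeed in $R_4$ and
$R_6$ its ends are joined by at most one other line, and Wick ordering forbids further contractions
between them. In the terms with $\mu$, one of its ends has degree two.

By Taylor's formula,
\[
|R_*(X+K)-R_*(X)|\le\sum_{n=1}^6\bigl\|(S^{1/2})^{\otimes n}R_*^{(n)}(X)\bigr\|_2\;\|S^{-1/2}K\|_2^n .
\]
The second moment of the first factor is a sum of Feynman graphs, made of two copies of $R_*$ joined by $n$
lines $S$. They have at least four vertices, so they are $\preceq\Lambda^{-1}$ by Lemma \ref{power}. The
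difference is therefore $\preceq\Lambda^{-1/2}$.

It remains to consider $\E R_*(X)$, a sum of Feynman graphs other than the melon. By Lemma \ref{power} all
contributions are $\preceq\Lambda^{-1}$, except that of the triangle with all scales at least $1$. There every
line has range at most $10$, so this contribution is exactly ${\rm const}\,|\T|$. \qed

\subsection{The Loop Vertices}

In this subsection all sides lie in $[L,2L]$ and $t=t_0$. Thus $\Lambda\simeq N^{1/12}$,
$|\tau|+|z|\lesssim\Lambda$, and $|\T|\lesssim(\log N)^3$. In particular $|\T|\le t_0^4$ for $N$ large. Let $\Pi$
be the bubble, that is the positive operator with kernel $\Gamma(x)^2$. It satisfies
$\Tr\tilde\sigma^2=\la\sigma,\Pi\sigma\ra$ and $\Tr\Pi=\tau^2|\T|$.

\begin{lemma}\label{saddle}
$\log Z_{t_0}(k)=-\frac12\Tr\log_2(1+\lambda\Pi)+O(N^{-1/5})$.
\end{lemma}

\prf Let $\Omega$ be the event that the three seminorms
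\[
\la\sigma,\Pi\sigma\ra^{1/2},\qquad\Lambda^{-1}|\la\sigma,z+|k|^2\ra|,\qquad\|\Gamma^{1/2}\sigma k\|_2
\]
are at most $N^{1/10}$. Since $\|k\|_\infty\lesssim1$, their means are $\lesssim\Lambda|\T|^{1/2}$ and their
Lipschitz constants in $\sigma\in L^2$ are $\lesssim|\T|^{1/2}$. By Gaussian concentration, the complement of
$\Omega$ has probability $\lesssim\exp(-cN^{1/5}/|\T|)$ for some $c>0$.

For real $x$ we have $|\log_2(1+ix)-x^2/2|\le|x|^3/3$. The resolvent in \eqref{loop} has norm at most $1$. So on
$\Omega$
\[
I(\sigma)=e^{-\frac\lambda2\la\sigma,\Pi\sigma\ra}\bigl(1+O(N^{-1/5})\bigr).
\]
Off $\Omega$ we use $|I|\le1$. By Jensen's inequality,
\[
\E_\sigma e^{-\frac\lambda2\la\sigma,\Pi\sigma\ra}=\det(1+\lambda\Pi)^{-1/2}\ge e^{-\lambda\tau^2|\T|/2}
\ge e^{-O(1)N^{1/6}|\T|}.
\]
Since $1/6<1/5$, the complement of $\Omega$ is negligible relative to this quantity. The prefactor in \eqref{IF}
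is $\exp(\frac\lambda2\Tr\Pi+O(N^{-1/2}))$, which turns $\log$ into $\log_2$. \qed

\begin{lemma}\label{ring}
$\Tr\log_2(1+\lambda\Pi)={\rm const}\,|\T|+O(N^{-1/7})$.
\end{lemma}

\prf Let $\Gamma^\infty=G-\sum_{j\ge t_0}C_j$ and $\Pi^\infty=(\Gamma^\infty)^2$ be the infinite lattice kernels.
We have $|\Gamma^\infty(x)|\lesssim\Lambda e^{-3m|x|_\infty/4}$. Hence $\Pi$ differs pointwise from the
periodization of $\Pi^\infty$ by $O(\Lambda^2e^{-mL/2})$. Both operators are positive, and
$|\frac d{dx}\log_2(1+x)|\le x$ for $x\ge0$. By Parseval's identity, replacing one by the other changes the trace by
$O(|\T|^2\Lambda^4e^{-mL/2})=O(N^{-1/7})$.

Let $y$ be parallel to an axis, with $|y|\le m/2$. For small $\eps$,
\[
{\rm Re}\,\hat A(p+iy)\ge m^2-2\eps^{-2}\bigl(\cosh(\eps m/2)-1\bigr)>0 .
\]
The Fourier transform of $G^2$ at $p+iy$ is the convolution of $\hat G(\cdot+iy)$ with $\hat G>0$, so it has
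positive real part. The kernel $G^2-\Pi^\infty$ has range at most $10$ and $L^1$ norm $O(\Lambda^{-1})$, by
\eqref{slice}. Thus ${\rm Re}\,\lambda\hat\Pi^\infty(p+iy)\ge-1/2$ for $N$ large, whatever the value of $\lambda$.

It follows that $\log_2(1+\lambda\hat\Pi^\infty)$ is analytic in this strip and bounded by
$O(1)|\hat\Pi^\infty|^2$, whose integral in $p$ is $O(\Lambda^4)$. Its inverse Fourier transform is therefore
$O(\Lambda^4e^{-m|x|_\infty/2})$. We conclude by Poisson summation. \qed

\noindent{\bf Proof of Proposition \ref{finite}\;\;} Integrate Proposition \ref{flow} from $t_0$ to $J+1$, and use
the last two lemmas. Since $2^{-t_0/2}\le N^{-1/24}$,
\[
\log Z_{J+1}(k)=|\T|\Bigl({\rm const}+\frac N2(b_{J+1}-b_{t_0})\,\delta\Bigr)+O(N^{-1/25}).
\]
This gives the second claim. Now insert the formula in \eqref{link}. The terms in $b_{J+1}\delta$, which for $d=3$
diverge with the cutoff and depend on the torus, cancel exactly. By \eqref{free}, the other terms in $\delta$ and
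the free determinant contribute ${\rm const}\,|\T|+O(|\T|N^{-0.95\eta})$. \qed

\subsection{Final Bounds}

We apply Lemma \ref{double} with $\vartheta=N^{-0.9\eta}$. The rate $\gamma$ does not depend on $\eps$, and tends
to $0.9\,\eta m/(1+\eta)$ as $N\to\infty$. For $N$ large we thus have $\gamma\ge\eta m/2$, and $\gamma\ge m/30$ if
$\eta=1/25$.

\paragraph{Infinite volume and clustering.}
The first step follows \cite{OA2}. Let $F$ be a bounded function of the field in a slab of width $w$ orthogonal to
direction $i$. It is represented by an operator whose kernel is dominated by that of
$\|F\|_\infty e^{-w(H_i-E_0)}$, so its norm is at most $\|F\|_\infty$. Separate the ground state in the numerator and
denominator of $\la F\ra_\ell$. This shows that $\la F\ra_\ell$ differs from its value on the cylinder
$\ell_i=\infty$ by at most $2\|F\|_\infty x_i$, with $x_i$ evaluated at length $\ell_i-w$.

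Suppose that $F$ is supported in a cube of side $L_n$. By \eqref{pure}, $\la F\ra_\ell$ then varies by
$O(\|F\|_\infty e^{-\gamma L_n})$ for $\ell\in[2L_n,4L_n]^d$. Summing over $n$ we obtain a limit $\la F\ra_\infty$, with
\begin{equation}\label{TV}
|\la F\ra_\ell-\la F\ra_\infty|\lesssim\|F\|_\infty e^{-\gamma L_n}
\end{equation}
uniformly in $\eps$. This holds for cubes of side at least $2L_n$, and for the cylinders obtained from them by sending
one side to infinity.

On the cylinder with transverse sides $2L_n$, \eqref{pure} gives $E_1-E_0\ge\gamma-O(1/L_n)$. Letting $n\to\infty$, we
find for supports separated by a slab of width $r$
\begin{equation}\label{cluster}
|\la FF'\ra_\infty-\la F\ra_\infty\la F'\ra_\infty|\le\|F\|_\infty\|F'\|_\infty e^{-\gamma r}.
\end{equation}

\paragraph{Ultraviolet limit.}
Fix $N$, a cube with integer side at least $L$, and a smooth $h$ with $\|h\|_2<1$. By Proposition \ref{flow}, for
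large $t$,
\[
\log\frac{Z_{J+1}(k)}{Z_{J+1}(0)}=\log\frac{Z_t(k)}{Z_t(0)}+O(2^{-t/3})
\]
uniformly in $\eps$. At fixed $t$, the ratio on the right converges as $\eps\to0$. Indeed the symbols $\hat C_j$
converge and are dominated as in \eqref{symbol}, so the fields $W_t+k$ can be coupled to converge uniformly; the
numbers $\mu_t$ and $\Gamma_t(0)$ converge; and $e^{-V_t}$ is uniformly bounded. The ratio is also bounded uniformly in
$h$, because $Z_t(0)\ge1$ by Jensen's inequality.

By \eqref{source}, the Laplace transforms therefore converge and stay bounded on this ball. Hence the measures on a
fixed torus converge weakly. With \eqref{TV} this gives the joint limit $\nu^N$. The invariances, reflection positivity
and \eqref{cluster} pass to the limit. Observables at positive times are dense in the Osterwalder--Schrader Hilbert space
\cite{GJ}, so the spectral theorem gives (ii).

\paragraph{Moments and the limit $N\to\infty$.}
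Gaussian domination \cite{FSS} states that $\la e^{\la w,\nabla_1\Phi_1\ra}\ra\le e^{\|w\|_2^2/2}$ for any $w$. Let $f$
be a test function and $f_r$ its translate by $r$ along the first axis. Then $f-f_r=\nabla_1^*w$ with
$\|w\|_2\le r\|f\|_2$. By symmetry, $\la f_r,\Phi_1\ra\le0$ with probability at least $1/2$. So \eqref{cluster} gives, in
the infinite lattice,
\[
\tfrac12\,{\rm Prob}\bigl(\la f,\Phi_1\ra>u\bigr)\le e^{-u^2/(2r^2\|f\|_2^2)}+O_f(e^{-\gamma r}).
\]
Taking $r\simeq\sqrt u$ bounds all moments, uniformly in $\eps$ and $N$. This completes (i).

On the cube of side $2L$, Proposition \ref{finite} and \eqref{source} show that $\Phi_1$ converges in law to the free
field of mass $m$ as $N\to\infty$, uniformly in $\eps\le1/N$. By \eqref{TV} with $n=0$, the same is true under $\nu^N$.
The moments converge too, since they are uniformly bounded.

Take a non-zero $f\ge0$ supported at positive times, and let $c_N(r)$ be the two-point function of $f_r$ and the time
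reflection of $f$. Then $c_N(r)\le e^{-m_Nr}c_N(0)$, while $\lim_Nc_N(r)=e^{-mr+o(r)}$. Hence $\limsup m_N\le m$.

\paragraph{Lower bound on the mass of the field.}
We now take $\eta$ arbitrarily small, and return to the lattice. Let
$O={\rm diag}(-1,-1,1,\dots,1)\in SO(N)$, under which $\Phi_1$ is odd. Let $y$ be the part of the sum $x_1$ which comes
from $O$-odd states. Let $\cZ^O=\Tr(Oe^{-\ell_1H_1})>0$ be the partition function with boundary condition twisted by $O$
in direction $1$. Then
\[
\zeta\equiv\log\frac{\cZ}{\cZ^O}=-\log\Bigl(1-\frac{2y}{1+x_1}\Bigr)\ge0,\qquad
y\le\zeta\le4y\quad\mbox{if }x_1\le1/4 .
\]
In a direction $i\ne1$, $\cZ^O$ is still the trace of a power of a positive transfer operator. So it is log-convex in
$\ell_i$, and $\zeta-\psi_i$ is concave in $\ell_i$. Comparing the lengths $\ell_i/2$, $\ell_i$ and $2\ell_i$, and using
$\zeta\ge0$, we get
\begin{equation}\label{twist}
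\zeta(2\ell_i)\le3\zeta(\ell_i)+3\psi_i(\ell_i/2).
\end{equation}

Fix a power of two $D\ge16/\eta$, and then take $N$ large. Put $s_n=2^nDL$, and let $\zeta_n$ be the value of $\zeta$ at
$\ell=(s_n,Ds_n,\dots,Ds_n)$. By \eqref{pure}, $x_1\le1/4$ on all the tori used below.

To start the induction, consider $\ell=(L,D^2L,\dots,D^2L)$. For $N\ge5$, a non-trivial irreducible representation of
$SO(N)$ has dimension at least $N$. So a level $E$ which contains an odd state satisfies $Ne^{-L(E-E_0)}\le x_1\le1$.
Multiplying the first side by $D$, we get $y\le N^{1-D}$ and $\zeta_0\le4N^{1-D}$.

For the induction step, let $\ell_1=s_n$ and let the other sides lie in $[s_n,2Ds_n]$. For $i\ne1$, \eqref{pure} gives
$x_i\le4De^{-\gamma s_n}\le e^{-\gamma s_n/2}$ at $\ell_i=s_n$. Hence $\psi_i\le e^{-\gamma Ds_n/4}\le e^{-2ms_n}$ at
$\ell_i=Ds_n/2$. We double the transverse sides with \eqref{twist}. Then we double the first side, which replaces $y$ by
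at most $y^2$. The result is
\[
\zeta_{n+1}\le4\bigl(9\zeta_n+12e^{-2ms_n}\bigr)^2 .
\]
Thus $w_n=600(\zeta_n+e^{-2ms_n})$ satisfies $w_{n+1}\le w_n^2$ and $w_0\le3000N^{1-D}$. On the cylinder with transverse
sides $Ds_n$, every odd state therefore has
\[
E-E_0\ge\bar m\equiv\frac{(D-1)\log N-\log3000}{DL}.
\]
This bound depends neither on $n$ nor on $\eps$. Hence \eqref{cluster} holds with rate $\bar m$ for odd observables, and
it does so under $\nu^N$ as well. So $H\ge\bar m$ on the odd subspace, and
\[
\liminf_{N\to\infty}m_N\ge\Bigl(1-\frac1D\Bigr)\frac m{1+\eta}.
\]
Letting $\eta\to0$, and with it $D\to\infty$, gives (iii). Theorem \ref{main} is proved. \qed

\begin{thebibliography}{99}
\small
\bibitem{RW} V. Rivasseau and Z. Wang, Corrected loop vertex expansion for $\Phi^4_2$ theory,
J. Math. Phys. 56 (2015) 062301, arXiv:1406.7428.
\bibitem{LVE} V. Rivasseau, Constructive matrix theory, JHEP 09 (2007) 008.
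\bibitem{MLVE} R. Gurau and V. Rivasseau, The multiscale loop vertex expansion,
Ann. Henri Poincar\'e 16 (2015).
\bibitem{GJS} J. Glimm, A. Jaffe and T. Spencer, The Wightman axioms and particle structure in the
$P(\phi)_2$ quantum field model, Ann. Math. 100 (1974).
\bibitem{FO} J. Feldman and K. Osterwalder, The Wightman axioms and the mass gap for weakly coupled
$(\phi^4)_3$ quantum field theories, Ann. Phys. 97 (1976).
\bibitem{MS} J. Magnen and R. S\'en\'eor, The infinite volume limit of the $\varphi^4_3$ model,
Ann. Inst. H. Poincar\'e A 24 (1976).
\bibitem{DHYZ} P. Duch, M. Hairer, J. Yi and W. Zhao, Ergodicity of infinite volume $\Phi^4_3$ at
high temperature, preprint (2025).
\bibitem{Ku2} A. Kupiainen, $1/n$ expansion for a quantum field model, Commun. Math. Phys. 74 (1980).
\bibitem{BR} C. Billionnet and P. Renouard, Analytic interpolation and Borel summability of the
$(\frac\lambda N|\Phi_N|^{:4})_2$ models I, Commun. Math. Phys. 84 (1982).
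\bibitem{SSZZ} H. Shen, S. Smith, R. Zhu and X. Zhu, Large $N$ limit of the $O(N)$ linear sigma model
via stochastic quantization, arXiv:2005.09279.
\bibitem{DS} M. G. Delgadino and S. A. Smith, Mass generation for the two dimensional $O(N)$ linear
sigma model in the large $N$ limit, arXiv:2601.19630.
\bibitem{SZZ} H. Shen, R. Zhu and X. Zhu, Large $N$ limit of the $O(N)$ linear sigma model in 3D,
arXiv:2102.02628.
\bibitem{Ku1} A. Kupiainen, On the $1/n$ expansion, Commun. Math. Phys. 73 (1980).
\bibitem{Ko} C. Kopper, Mass generation in the large $N$ nonlinear $\sigma$-model,
Commun. Math. Phys. 202 (1999) 89--126.
\bibitem{IT} K. R. Ito and H. Tamura, $N$ dependence of upper bounds of critical temperatures of 2D
$O(N)$ spin models, Commun. Math. Phys. 202 (1999).
\bibitem{OA1} OpenAI, Exponential decay in two-dimensional classical $O(n)$ models, preprint
(September 2026), github.com/openai/math.
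\bibitem{DHY} J. Ding, F. Huang and P. Yang, Exponential decay for the two-dimensional Heisenberg
model, arXiv:2611.04908.
\bibitem{OA2} OpenAI, Sharp mass bounds for the two-dimensional $O(4)$ model, preprint
(September 2026), github.com/openai/math.
\bibitem{BG} N. Barashkov and M. Gubinelli, A variational method for $\Phi^4_3$, Duke Math. J. 169 (2020).
\bibitem{Gr} T. Grover, Extensions of the Haldane gap proof: higher dimensions, near degeneracy,
fermions and tensor-network states, arXiv:2611.07400.
\bibitem{Ba} R. Bauerschmidt, A simple method for finite range decomposition of quadratic forms and
Gaussian fields, Probab. Theory Relat. Fields 157 (2013).
\bibitem{Pol} J. Polchinski, Renormalization and effective Lagrangians, Nucl. Phys. B 231 (1984).
\bibitem{Ja} S. Janson, \emph{Gaussian Hilbert Spaces}, Cambridge University Press (1997).
\bibitem{Riv} V. Rivasseau, \emph{From Perturbative to Constructive Renormalization},
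Princeton University Press (1991).
\bibitem{Fo} H. F\"ollmer, An entropy approach to the time reversal of diffusion processes,
Lect. Notes Control Inf. Sci. 69, Springer (1985).
\bibitem{BD} M. Bou\'e and P. Dupuis, A variational representation for certain functionals of Brownian
motion, Ann. Probab. 26 (1998).
\bibitem{GJ} J. Glimm and A. Jaffe, \emph{Quantum Physics: A Functional Integral Point of View},
Springer (1987).
\bibitem{FSS} J. Fr\"ohlich, B. Simon and T. Spencer, Infrared bounds, phase transitions and continuous
symmetry breaking, Commun. Math. Phys. 50 (1976).
\end{thebibliography}

\end{document}
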